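\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\cN}{\mathcal{N}}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\setlist[enumerate]{leftmargin=*,label=\textnormal{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}
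\title[K\"ahler-Ricci flow and rational curves]{Finite time singularities of polarized K\"ahler-Ricci flows of bounded geometry are caused by rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the K\"ahler-Ricci flow starting from a complete polarized K\"ahler manifold of bounded geometry exists precisely until the area of some rational curve reaches zero. It follows that the flow of every complete K\"ahler metric of bounded geometry on $\IC^n$ is immortal, and that a complete polarized K\"ahler manifold of bounded geometry with uniformly positive scalar curvature contains a rational curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $(M,\omega_0)$ be a complete connected K\"ahler manifold of complex dimension $n$ with bounded curvature. The K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial\omega_t}{\partial t}=-\rho_t,
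\end{equation}
where $\rho_t$ is the Ricci form of $\omega_t$, has a unique maximal solution $(\omega_t)_{t\in[0,T)}$ whose curvature is bounded on compact subintervals \cite{Shi,CZ}. If $T<\infty$, then the curvature is unbounded as $t\to T$. A basic problem is to determine $T$ from the complex geometry of $M$.

One obstruction to long time existence is immediate. By a \emph{rational curve} we mean a non-constant holomorphic map $u:\IP^1\to M$, and we write $\ell(u):=-\deg u^*K_M$. The area of $u$ decreases at the constant rate $2\pi\ell(u)$, so that
\begin{equation}\label{upper}
T\leq T_{\rm rat}:=\inf\left\{\frac{1}{2\pi\ell(u)}\int_{\IP^1}u^*\omega_0\ \middle|\ u\text{ is a rational curve with }\ell(u)>0\right\},
\end{equation}
where $\inf\emptyset=\infty$. For compact $M$, Tian-Zhang \cite{TZ} proved that $T$ is the first time at which the class $[\omega_0]-t[\rho_0]$ fails to be K\"ahler. When $[\omega_0]$ is integral, their theorem and Mori's cone theorem \cite{Mori} give $T=T_{\rm rat}$. For the corresponding results on contractions and rational curves for general compact K\"ahler manifolds, see \cite{HX,LSWZ}.

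Much less is known when $M$ is non-compact. Lott-Zhang \cite{LZ} characterized $T$ by the existence of a bounded potential making $\omega_0-t\rho_0$ uniformly positive; see also \cite{CLT2}. This is an analytic condition on $\omega_0$, and it does not say whether a singularity can form on a given manifold, not even on $\IC^n$. Long time existence has been obtained under further hypotheses, such as non-negative bisectional curvature with decay \cite{Shi}, the existence of suitable global potentials \cite{CT}, or $U(n)$-symmetry together with conditions at infinity \cite{CLT1}. Some hypothesis is needed. A metric on $\IC$ with a hyperbolic cusp has bounded curvature and finite area, and its flow becomes singular in finite time (cf.~\cite{LZ}). Products give such examples on every $\IC^n$.

We say that $\omega_0$ has \emph{bounded geometry} if it is complete with bounded curvature and positive injectivity radius. We say that $\omega_0$ is \emph{polarized} if its integrals over the classes in $\pi_2(M)$ form a discrete subgroup of $\mathbb{R}$. This holds if $\omega_0$ is a multiple of the curvature form of a line bundle, and it holds for every $\omega_0$ if $\pi_2(M)$ is cyclic or torsion. In this article, we prove that $T=T_{\rm rat}$ for all polarized metrics of bounded geometry.

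\subsection{Main result}

\begin{mtheorem}\label{main}
Let $(M,\omega_0)$ be a polarized K\"ahler manifold of bounded geometry, and let $[0,T)$ be the maximal interval on which the K\"ahler-Ricci flow starting from $\omega_0$ exists with bounded curvature. Then $T=T_{\rm rat}$. If $T<\infty$, then there is a rational curve $u$ in $M$ with
$$1\leq\ell(u)\leq n+1\qquad\text{and}\qquad\int_{\IP^1}u^*\omega_0=2\pi T\ell(u).$$
\end{mtheorem}

There is no assumption on the sign of the curvature or on the asymptotics of $\omega_0$, and $M$ need not have finite topological type or admit a compactification. Theorem \ref{main} has the following consequences, the second of which does not mention the flow.

\begin{mcorollary}\label{cor}
Let $(M,\omega_0)$ be a K\"ahler manifold of bounded geometry.
\begin{enumerate}
\item If $\pi_2(M)$ is torsion, for instance if $M=\IC^n$, then $T=\infty$. The same is true if $M$ is Stein and $\omega_0$ is polarized.
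\item If $\omega_0$ is polarized and $\tr_{\omega_0}\rho_0\geq c>0$, then $M$ contains a rational curve of area at most $2\pi n(n+1)/c$.
\end{enumerate}
\end{mcorollary}

In particular, a manifold with torsion $\pi_2$ carries no K\"ahler metric of bounded geometry and uniformly positive scalar curvature, although $\mathbb{R}^{2n}$ carries such a Riemannian metric for $n\geq2$. Along the way we obtain non-compact versions of the rationality and base point free theorems (Propositions \ref{rational} and \ref{bpf}). The cusp shows that the assumption on the injectivity radius cannot be dropped. We expect that the polarization can be, but our proof uses it and we do not treat metrics whose periods are dense.

\subsection{Outline of Proof}
The starting point is an idea of Conlon-Hallgren-Ma \cite{CHM}. To study a compact surface on which the flow contracts a $(-1)$-curve, they use the logarithm of the norm of the Jacobian of the blowdown map. This function is a Ricci potential, and it solves the heat equation up to a source on the contracted curve. Testing against the conjugate heat kernel gives a gradient estimate without any curvature bound, and the potential then yields a plurisubharmonic function that locates the compact curves of the singularity model.

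For us the contraction is unknown, and so we run this argument in the opposite direction. Let $L$ be a line bundle with curvature $\omega_0$. Every holomorphic section $\sigma$ of $L^k\otimes K_M^m$ can play the role of the Jacobian: for a suitable family of Hermitian metrics, $\log|\sigma|^2$ solves the heat equation up to a constant and a source on $\{\sigma=0\}$. We use the flow to construct such sections, and the sections to construct the contraction. The setup is described in Section 2.

In Section 3, we prove a gradient estimate for $\sigma$ by integrating against the conjugate heat kernel (Proposition \ref{gradient}). The Ricci curvature enters with a coefficient that vanishes at time $m/k$, and this is just enough for it to be integrable. Applying H\"ormander's estimate near a shrinking soliton, we then produce a section which does not vanish at a prescribed point (Proposition \ref{peak}). This is a partial $C^0$-estimate, and it follows the peak section method of Tian \cite{Tian} and Donaldson-Sun \cite{DS}, including their treatment of holonomy. Estimates of this type along the flow on compact manifolds appear in \cite{CW,JST,JS2}, where either a scalar curvature bound or the contraction is available from the outset; see \cite{HZ} for singular solitons. We can assume neither. In particular, we cannot use the Type I estimate of Jian-Song \cite{JS1}, whose proof takes the contraction theorem \cite{HX} as an input.

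In Section 4, we use the Ricci potential built from all of the sections to bound the scalar curvature for a definite time after $m/k$, by a maximum principle in the style of Song-Tian \cite{ST}. This forces $T$ to be rational. A second application of Section 3 shows that a multiple of $L+TK_M$ is uniformly generated by its $L^2$ sections.

In Section 5, we find that a pointed limit of $M$ contains a compact curve on which $L+TK_M$ is trivial. The curve could a priori exist only in the limit. We rule this out by playing bend-and-break against the topology of Stein manifolds, in the spirit of Wi\'sniewski's work on deformations of nef values \cite{Wis}.

Appendices A and B contain two lemmas, on almost flat line bundles and on the persistence of rational curves.

\section{Preliminaries}

\subsection{Ricci flow theory}

\subsubsection{Basic definitions and estimates}
For a solution $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ of \eqref{krf}, we write $R=\tr_\omega\rho$, $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, $\Box=\partial_t-\Delta$, and $|\nabla v|^2=g^{i\bar j}v_iv_{\bar j}$. The Riemannian metric $g=2\omega(\cdot,J\cdot)$ solves $\partial_tg=-2\Ric$, with Laplacian $\Delta$ and scalar curvature $R$. Its volume measure is $dg$. For real $v$, we have
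\begin{equation}\label{bochner}
\Box R=|\rho|^2\geq\frac{R^2}{n},\qquad
\Box|\nabla v|^2=-|v_{ij}|^2-|v_{i\bar j}|^2+2\operatorname{Re}\langle\nabla\Box v,\nabla v\rangle.
\end{equation}
Thus $R\geq-n/(t-a)$ if the flow is defined on $[a,t]$.

If $\omega_0$ has bounded geometry, then on compact subintervals of $(0,T)$ all derivatives of the curvature are bounded and the injectivity radius is bounded from below \cite{Shi}. On such intervals, every function to which we apply the maximum principle is bounded, and every function that we integrate against a heat kernel has bounded derivatives.

The following extension criteria are essentially those of \cite{Zhang} and \cite{LZ}.

\begin{lemma}\label{extend}
Suppose that $\omega_0$ has bounded geometry, $T<\infty$, and $t_0\in(0,T)$.
\begin{enumerate}
\item $R$ is not bounded from above on $M\times[t_0,T)$.
\item There is no smooth function $\phi$, with $\phi$ and $\ddbar\phi$ bounded, such that $\omega_{t_0}-(T-t_0)\rho_{t_0}+\ddbar\phi\geq c\,\omega_{t_0}$ for some $c>0$.
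\end{enumerate}
\end{lemma}

\begin{proof}
Translate time so that $t_0=0$, and set $\varphi:=\int_0^t\log(\omega_s^n/\omega_0^n)\,ds$. Then $\omega_t=\omega_0-t\rho_0+\ddbar\varphi$ and $\ddot\varphi=-R$, so $\varphi$ and $\dot\varphi$ are bounded from above. If (i) fails, then $\dot\varphi$ is bounded from below. The same is true if (ii) fails, because for $T'$ slightly larger than $T$,
$$\Box\big((T'-t)\dot\varphi+\varphi-\phi+nt\big)=\tr_{\omega_t}\big(\omega_0-T'\rho_0+\ddbar\phi\big)\geq0.$$
In either case, $\varphi$ and $\dot\varphi$ are bounded. Now $\Box(t\dot\varphi-\varphi-nt)=-\tr_{\omega_t}\omega_0$, while the Schwarz lemma gives $\Box\log\tr_{\omega_t}\omega_0\leq C\tr_{\omega_t}\omega_0$. The maximum principle therefore bounds $\tr_{\omega_t}\omega_0$. As $\dot\varphi$ is bounded, the metrics $\omega_t$ are uniformly equivalent to $\omega_0$. The interior estimates of \cite{SW} then bound the curvature up to time $T$, a contradiction.
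\end{proof}

\subsubsection{Conjugate heat kernels}
Fix $(x,t_*)$, and for $t<t_*$ write
$$d\nu_t=K(x,t_*;\cdot\,,t)\,dg_t=(4\pi(t_*-t))^{-n}e^{-f}dg_t$$
for the conjugate heat kernel measure based at this point. Then $\frac{d}{dt}\int v\,d\nu_t=\int\Box v\,d\nu_t$. By \eqref{bochner}, the function $\overline R(t):=\int R\,d\nu_t$ satisfies $\overline R'\geq\overline R^2/n$, whence
\begin{equation}\label{Rbar}
\overline R'=\int|\rho|^2d\nu_t,\qquad \overline R(t)\leq\min\left\{R(x,t_*),\frac{n}{t_*-t}\right\}.
\end{equation}
The pointed Nash entropy $\cN_{x,t_*}(s):=\int f\,d\nu_{t_*-s}-n$ is non-positive and non-increasing in $s$. By \cite[Theorem 7.1]{Bam1}, if $R\geq-n$ on $[t_*-s,t_*]$ and $s\leq1$, then
\begin{equation}\label{HK}
K(x,t_*;\cdot\,,t_*-s)\leq C(n)s^{-n}e^{-\cN_{x,t_*}(s)}.
\end{equation}
Here and below we use that the results of \cite{Bam1,Bam2,Bam3} hold for complete flows with bounded curvature on compact time intervals \cite[Appendix A]{Bam4}.

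\subsubsection{Compactness theory}
We need the following part of Bamler's theory.

\begin{theorem}[\cite{Bam2}, {\cite[Theorems 2.4, 2.5, 2.10, 2.18]{Bam3}}]\label{bamler}
Let $(M_i,(g_{i,t})_{t\in[-T_i,0]})$, $T_i\to\infty$, be complete $2n$-dimensional Ricci flows with bounded curvature. Let $x_i\in M_i$, and suppose that $\cN_{x_i,0}(s)\to W>-\infty$ for every $s>0$. After passing to a subsequence, there are a connected, possibly incomplete, Riemannian manifold $(X,g_X)$ and $f\in C^\infty(X)$ with the following properties. Equip $X\times(-\infty,0)$ with the metrics $g_t=|t|g_X$ and the vector field $\partial_{\mathfrak t}=\partial_t+\nabla^{g_t}f$.
\begin{enumerate}
\item $\Ric+\nabla^2f=\frac{g_t}{2|t|}$, \ $|t|(R+|\nabla f|^2)=f-W\geq0$, \ and $\int_Xe^{-f}dg_X=(4\pi)^n$.
\item There are time-preserving open embeddings $\psi_i$ of an exhaustion of $X\times(-\infty,0)$ into $M_i\times[-T_i,0]$ under which $g_i$, the time vector fields, and the potentials $f_i$ of the conjugate heat kernels at $(x_i,0)$ converge locally smoothly to $g$, $\partial_{\mathfrak t}$, and $f$.
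\item For each $\epsilon>0$, there is $\chi\in C_c^\infty(X)$ with $0\leq\chi\leq1$ and
$$\int_X\big(|\nabla\chi|^2+(1-\chi)^2\big)e^{-f}dg_X\leq\epsilon.$$
\end{enumerate}
\end{theorem}

Here $X$ is the regular part of the limiting soliton. The singular set has Minkowski codimension at least four, so its $r$-neighborhood has volume $O(r^3)$ in each bounded set. Since $f\geq W$, one obtains (iii) by multiplying a cutoff in the distance to the singular set by a cutoff in the distance to a fixed point; cf.~\cite[Section 3]{JS1}.

\subsection{Polarized flows}

\begin{definition}\label{polarized}
A \emph{polarized flow} is a solution of \eqref{krf} on an interval $I\supseteq[-2,0)$, with bounded geometry of all orders on compact subintervals, together with a holomorphic line bundle $E$ and Hermitian metrics $|\cdot|_t$ on $E$ whose curvature forms $\Theta_t$ satisfy
\begin{equation}\label{pol}
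\Theta_t=\omega_t+t\rho_t,\qquad\partial_t\log|\cdot|_t^2=-tR.
\end{equation}
It is \emph{$Y$-noncollapsed} if $\cN_{x,t}(s)\geq-Y$ whenever $t\geq-1$ and $t-s\geq-2$. For a section $\sigma$ of $E$, we set $\|\sigma\|^2:=\int_M|\sigma|^2_{-1}\,dg_{-1}$.
\end{definition}

For $j\in\mathbb{N}$, the metrics $j\omega_{t/j}$ and $|\cdot|_{t/j}^{j}$ define a $Y$-noncollapsed polarized flow with line bundle $E^j$. We call it the \emph{$j$-th rescaling}, and we denote its norm by $\|\cdot\|_j$. The quantity $|t|R$ is unchanged by rescaling.

\begin{lemma}\label{source}
Suppose that $\omega_0$ has bounded geometry and is the curvature form of a Hermitian holomorphic line bundle $L$, and that $T<\infty$. Then there exists $Y$ such that for all integers $k\geq8/T$ and $m\in[3kT/4,kT]$, the metrics
$$k\,\omega_{(m+t)/k},\qquad t\in[-2,kT-m),$$
belong to a $Y$-noncollapsed polarized flow with line bundle $E=L^k\otimes K_M^m$.
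\end{lemma}

\begin{proof}
The metric $|\cdot|$ on $E$ induced by $L$ and $\omega_0$ has curvature $k\omega_0-m\rho_0$. In the original time variable, set
$$|\cdot|_t^2:=|\cdot|^2\exp\int_0^t(m-ks)R\,ds.$$
Since $\partial_t\rho=\ddbar R$, this metric has curvature $k\omega_t+(kt-m)\rho_t$. After the change of variables, we get \eqref{pol}.

For $t\geq T/2$, the function $K(x,t;\cdot\,,\cdot)$ solves the conjugate heat equation with unit mass on $M\times[T/8,T/4]$, where the geometry is bounded. The parabolic mean value inequality gives $K(x,t;\cdot\,,T/8)\leq C$ uniformly in $(x,t)$. Hence $\cN_{x,t}(t-T/8)\geq-Y$, and monotonicity of $\cN$ completes the proof.
\end{proof}

\section{Existence of peak sections}

In this section, we work on a $Y$-noncollapsed polarized flow. Note that $R\geq-n$ for $t\geq-1$. We begin with the analogue of the heat equation in \cite[Section 3]{CHM}.

\begin{prop}\label{equations}
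Let $\sigma\not\equiv0$ be a holomorphic section of $E$. Set $v:=\log|\sigma|^2_t$ and $P:=|\nabla\sigma|_t^2$.
\begin{enumerate}
\item $\ddbar v=-\omega_t-t\rho_t+2\pi[\sigma=0]$, and $\Box v=n$ away from $\{\sigma=0\}$.
\item $\Box|\sigma|^2=n|\sigma|^2-P$.
\item $\Box P\leq nP-|\nabla\nabla\sigma|^2-|\Theta|^2|\sigma|^2+2|\Theta|P$, where $\nabla\nabla\sigma$ has type $(2,0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from \eqref{pol} and the Poincar\'e-Lelong formula. It suffices to check (ii) and (iii) where $\sigma\neq0$. There $P=e^v|\nabla v|^2$, so (ii) follows from (i). By \eqref{bochner},
$$\Box P=e^v\Big(n|\nabla v|^2-|v_{ij}+v_iv_j|^2-|v_{i\bar j}|^2-2v_{i\bar j}v_{\bar i}v_j\Big)$$
in normal coordinates. As $\nabla_i\nabla_j\sigma=(v_{ij}+v_iv_j)\sigma$ and $v_{i\bar j}=-\Theta_{i\bar j}$, this gives (iii).
\end{proof}

The only curvature term in (iii) is $t\rho$, and by \eqref{Rbar} its square is integrable against the conjugate heat kernel. This leads to the following estimate.

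\begin{prop}\label{gradient}
Let $\sigma$ be a holomorphic section of $E$ with $\|\sigma\|\leq1$.
\begin{enumerate}
\item $\sup_M|\sigma|_t^2+\int_M|\sigma|_t^2\,dg_t\leq C(n,Y)$ for all $t\in I\cap[-1,0]$.
\item Suppose that $t_*\in I\cap[-\frac18,0]$ and $|t_*|R(x,t_*)\leq A$, where $A\geq0$. If $\nu$ is based at $(x,t_*)$, then
$$\int_M|\nabla\sigma|^2\,d\nu_t\leq C(n,Y,A)\qquad\text{for all }t\in[-\tfrac14,t_*).$$
In particular, $|\nabla\sigma|^2(x,t_*)\leq C(n,Y,A)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $t\in[-1,0]$, we have $\partial_t(|\sigma|^2dg)=-(1+t)R|\sigma|^2dg\leq n|\sigma|^2dg$, which bounds the integral. By Proposition \ref{equations}(ii), $e^{-nt}|\sigma|^2$ is a subsolution of the heat equation, so \eqref{HK} bounds $|\sigma|^2$ for $t\geq-\frac12$. The bound at earlier times follows from $\partial_t\log|\cdot|^2=|t|R\geq-n$.

(ii) By (i), we may assume that $|\sigma|\leq1$ on $[-1,t_*]$. Following Shi, set $G:=(4+|\sigma|^2)P$. We have $|\nabla|\sigma|^2|\leq\sqrt P$ and $|\nabla P|\leq\sqrt P\,(|\nabla\nabla\sigma|+|\Theta||\sigma|)$, so that
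$$2\big|\nabla|\sigma|^2\big|\,|\nabla P|\leq\tfrac12P^2+4|\nabla\nabla\sigma|^2+4|\Theta|^2|\sigma|^2.$$
Proposition \ref{equations} now gives
$$\Box G\leq-\tfrac12P^2+6nP+10|\Theta|P\leq-\tfrac1{100}G^2+C(n)\big(1+t^2|\rho|^2\big).$$
Set $\overline G:=\int G\,d\nu_t$ and $\Lambda(t):=C(n)\int_{-1/2}^t(1+s^2\overline R'(s))\,ds\geq0$. By Jensen's inequality and \eqref{Rbar},
$$(\overline G-\Lambda)'\leq-\tfrac1{100}(\overline G-\Lambda)_+^2.$$
Therefore $\overline G(t)\leq\Lambda(t_*)+100/(t+\frac12)$. It remains to bound $\Lambda(t_*)$. Writing $|s|=|t_*|+(t_*-s)$, we see from \eqref{Rbar} that $|s|\overline R(s)\leq A+n$. Hence
$$\int_{-1/2}^{t_*}s^2\overline R'\,ds=t_*^2R(x,t_*)-\tfrac14\overline R(-\tfrac12)+2\int_{-1/2}^{t_*}|s|\overline R\,ds\leq2(A+n).\qedhere$$
\end{proof}

We next construct sections. The point is that $E$ becomes flat on a soliton once its metric is twisted by the soliton potential.

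\begin{prop}\label{peak}
Given $n,Y,A$, there exist $j_0\in\mathbb{N}$ and $\delta>0$ with the following property. If $t_*\in I\cap[-\delta,0]$ and $|t_*|R(x,t_*)\leq A$, then for some $j\leq j_0$ there is a holomorphic section $\sigma$ of $E^j$ with
\begin{equation}\label{peakeq}
\|\sigma\|_j^2\leq2(4\pi)^n\qquad\text{and}\qquad|\sigma|^2(x,t_*)\geq\tfrac12.
\end{equation}
\end{prop}

\begin{proof}
Otherwise, there are polarized flows and points $(x_i,t_i)$ with $-i^{-2}\leq t_i\leq0$ and $|t_i|R(x_i,t_i)\leq A$ for which \eqref{peakeq} fails for all $j\leq i$. The functions $\cN_{x_i,t_i}$ are monotone and uniformly bounded on $(0,1]$, so a subsequence converges pointwise. Let $W\in[-Y,0]$ be the limit at $0$ of the limiting function. If integers $k_i\leq\sqrt i$ tend to infinity slowly enough, then $\cN_{x_i,t_i}(s/k_i)\to W$ for all $s>0$.

Replace the $i$-th flow by its $k_i$-th rescaling. Then $|t_i|\leq i^{-3/2}$, and \eqref{peakeq} fails for all $j\leq\sqrt i$. Apply Theorem \ref{bamler} with basepoints $(x_i,t_i)$. As $t_i\to0$, we may take the embeddings $\psi_i$ to preserve the given time functions. We suppress them from the notation.

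Consider the Hermitian metrics $H_i:=|\cdot|_t^2\,e^{|t|(f_i-W)}$ on $E_i$. Let $\mathcal D_i$ be the unitary connection over spacetime that restricts to the Chern connection on each time slice and equals $\partial_t+\frac12\partial_t\log H_i$ in the time direction.

\begin{claim}\label{flat}
The functions $\partial_t\log H_i$ and the curvature of $\mathcal D_i$ converge to zero locally smoothly on $X\times(-\infty,0)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{flat}]
By \eqref{pol}, $\partial_t\log H_i=|t|R_i-(f_i-W)+|t|\partial_tf_i$. This tends to zero by Theorem \ref{bamler}(i), since $\partial_{\mathfrak t}f=|\nabla f|^2$. The spacetime components of the curvature are spatial derivatives of this function. The spatial components are $\omega_i-|t|(\rho_i+\ddbar f_i)$, and these tend to zero by the soliton equation.
\end{proof}

Fix $\epsilon>0$, let $\chi$ be as in Theorem \ref{bamler}(iii), and let $U\subseteq X$ be a compact smooth domain containing its support. By Lemma \ref{holonomy}, there exists $j$ such that along a subsequence, $E_i^j$ has a section $\xi_i$ over $U\times\{-1/j\}$ of unit $H_i^j$-norm with $|\mathcal D_i\xi_i|^2\leq\epsilon$ with respect to $g_X$.

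In the $j$-th rescaling, this slice lies at time $-1$, its metric converges to $g_X$, and $|\xi_i|^2_{-1}=e^{-(f_i-W)}$. For large $i$, we thus have $\|\chi\xi_i\|_j^2\leq(4\pi)^n+\epsilon$ and $\|\bar\partial(\chi\xi_i)\|_j^2\leq C(n)\epsilon$. Moreover $\Theta+\rho=\omega$ at time $-1$. H\"ormander's estimate on complete K\"ahler manifolds \cite[Th\'eor\`eme 4.1]{Dem} therefore provides a holomorphic section $\sigma$ of $E_i^j$ with
$$\|\sigma-\chi\xi_i\|_j^2\leq C(n)\epsilon.$$

Now let $\epsilon\to0$, and for each $\epsilon$ choose $i$ sufficiently large depending on $j$. The limit in Theorem \ref{bamler} is invariant under the dilations $(y,t)\mapsto(y,t/j)$, so the $j$-th rescalings still converge to it as in (ii) of that theorem. After relabeling, we obtain flows satisfying Claim \ref{flat}, basepoints $(x_i,t_i)$ with $t_i\to0$, and holomorphic sections $\sigma_i$ of $E_i$ such that
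\begin{equation}\label{contra}
\|\sigma_i\|^2\leq2(4\pi)^n,\qquad|\sigma_i|^2(x_i,t_i)<\tfrac12,
\end{equation}
and $|\sigma_i|^2\to e^{-(f-W)}$ in $L^1_{\rm loc}(X\times\{-1\})$.

\begin{claim}\label{gauss}
$|\sigma_i|^2\to e^{-|t|(f-W)}$ locally uniformly on $X\times[-1,0)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{gauss}]
The functions $h_i:=H_i(\sigma_i,\sigma_i)$ are locally uniformly bounded by Proposition \ref{gradient}(i). They are equicontinuous on compact sets by Claim \ref{flat} and interior estimates for holomorphic sections. Let $h$ be a subsequential limit. Then $h=1$ at time $-1$. By Claim \ref{flat}, $h$ is constant along the flow lines of $\partial_{\mathfrak t}$, and $\log h$ is harmonic on each time slice wherever $h>0$.

As $X$ is connected, unique continuation shows that if $h=1$ on a non-empty open subset of a slice, then $h=1$ on the whole slice. Following a small ball along $\partial_{\mathfrak t}$, we deduce that the set of times at which $h\equiv1$ is open in $[-1,0)$. It is also closed, so $h\equiv1$.
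\end{proof}

Fix $s\in(0,\frac14]$, and let $\nu^i$ be based at $(x_i,t_i)$. By Propositions \ref{equations}(ii) and \ref{gradient}(ii),
$$|\sigma_i|^2(x_i,t_i)\geq\int|\sigma_i|^2\,d\nu^i_{-s}-C(n,Y,A)s.$$
Claim \ref{gauss} then gives
$$\liminf_{i\to\infty}|\sigma_i|^2(x_i,t_i)\geq(4\pi)^{-n}\int_Xe^{-s(f-W)}e^{-f}dg_X-C(n,Y,A)s.$$
The right-hand side tends to $1$ as $s\to0$, contradicting \eqref{contra}.
\end{proof}

For $N\in\mathbb{N}$, let $(\sigma_a)$ be an orthonormal basis of the holomorphic sections of $E^N$ with respect to $\|\cdot\|_N$. The \emph{Bergman function} is $\beta:=\sum_a|\sigma_a|^2$, regarded as a function on spacetime. The series converges locally smoothly.

\begin{corollary}\label{bergman}
Given $n,Y,A$, there exist $N,\delta,C$ such that if $t_*\in I\cap[-\delta,0]$ and $|t_*|R(\cdot\,,t_*)\leq A$ on $M$, then at time $t_*$,
$$C^{-1}\leq\beta\leq C\qquad\text{and}\qquad\sum\nolimits_a|\nabla\sigma_a|^2\leq C.$$
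\end{corollary}

\begin{proof}
Take $N:=j_0!$ and $\delta\leq1/(8N)$. At each point, $\beta$ is the supremum of $|\sigma|^2$ over $\|\sigma\|_N=1$, and $\sum_a|\nabla\sigma_a|^2$ is at most $n$ times the supremum of $|\nabla\sigma|^2$. The upper bounds thus follow from Proposition \ref{gradient}, applied to the $N$-th rescaling. If $\sigma$ is as in \eqref{peakeq}, then Proposition \ref{gradient}(i), applied to the $j$-th rescaling, gives $\|\sigma^{N/j}\|_N\leq C$. As $|\sigma^{N/j}|^2(x,t_*)\geq2^{-N}$, the lower bound follows.
\end{proof}

\section{Rationality of the singular time}

Taking all sections at once replaces the singular source in Proposition \ref{equations}(i) by a smooth one, which the Schwarz lemma controls for a definite time.

\begin{prop}\label{scalar}
There exist $\delta\in(0,1)$ and $C$, depending only on $n$ and $Y$, such that every $Y$-noncollapsed polarized flow with $0\in I$ satisfies $t^2R\leq C$ for all $t\in I\cap[0,\delta]$.
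\end{prop}

\begin{proof}
Apply Corollary \ref{bergman} with $t_*=0$ and $A=0$, and pass to the $N$-th rescaling. The sections $\sigma_a$ define a holomorphic map $\Phi$ to a projective space, possibly of infinite dimension. The pullback $\theta\geq0$ of the Fubini-Study form is independent of time. With $b:=\log\beta$ and $e:=\tr_{\omega_t}\theta$, we have
\begin{equation}\label{potential}
\ddbar b=\theta-\omega_t-t\rho_t,\qquad\Box b=n-e.
\end{equation}
The parabolic Schwarz lemma gives
$$\Box e\leq-|\nabla d\Phi|^2+2e^2,\qquad|\nabla e|^2\leq e|\nabla d\Phi|^2.$$
In infinite dimensions, these follow by locally truncating the basis.

The function $G:=e+|\nabla b|^2$ equals $\beta^{-1}\sum_a|\nabla\sigma_a|^2$, so $G\leq C$ at $t=0$. By \eqref{bochner} and \eqref{potential},
$$\Box G\leq-|b_{i\bar j}|^2-|\nabla d\Phi|^2+2|\nabla e||\nabla b|+2e^2\leq-|b_{i\bar j}|^2+2G^2.$$
Hence $G\leq2C$ on $I\cap[0,\delta]$ for some $\delta=\delta(n,Y)$. Again by \eqref{potential}, $t^2|\rho|^2\leq3(|b_{i\bar j}|^2+e^2+n)$. Since
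$$\Box(t^2R)=2tR+t^2|\rho|^2\leq n+2t^2|\rho|^2,$$
we find that $\Box(t^2R+6G)\leq C$ on this interval. The maximum principle completes the proof.
\end{proof}

From here until the proof of Theorem \ref{main}, we assume that $\omega_0$ has bounded geometry and is the curvature form of a line bundle $L$, and that $T<\infty$.

\begin{prop}\label{rational}
$T$ is rational. Moreover, there exist $A$ and times $t_i\nearrow T$ such that $(T-t_i)R(\cdot\,,t_i)\leq A$ on $M$.
\end{prop}

\begin{proof}
Let $k,m$ be as in Lemma \ref{source}, with $m<kT$. If $kT-m\leq\delta$, then Proposition \ref{scalar} bounds $R$ from above near time $T$, contradicting Lemma \ref{extend}(i). Thus $kT-m>\delta$. If $T$ were irrational, then the fractional parts of $kT$ would accumulate at $0$, and $m=\lfloor kT\rfloor$ would violate this inequality for some large $k$. So $T$ is rational.

Now take $k$ large with $kT\in\mathbb{N}$, and $m=kT-1$. Proposition \ref{scalar} gives $R\leq Ck/\delta^2$ at the time $(m+\delta)/k$, which lies within $1/k$ of $T$.
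\end{proof}

\begin{prop}\label{bpf}
There exists $k\in\mathbb{N}$ with $kT\in\mathbb{N}$ and $t_0:=T-1/k>0$ for which the following holds. The bundle $E=L^k\otimes K_M^{kT}$ has a Hermitian metric with curvature $k\omega_{t_0}-\rho_{t_0}$, and the Bergman function $\beta$ of its $L^2$ holomorphic sections with respect to this metric and $\omega_{t_0}$ satisfies $C^{-1}\leq\beta\leq C$ on $M$.
\end{prop}

\begin{proof}
Choose an integer $k_0\geq8/T$ with $k_0T\in\mathbb{N}$, and consider the polarized flow of Lemma \ref{source} with parameters $(k_0,k_0T)$. It is defined on $[-2,0)$. By Proposition \ref{rational}, Corollary \ref{bergman} applies at some time $t_*<0$. Set $k:=Nk_0$. Since $R$ is bounded between the times $-1/N$ and $t_*$, the Hermitian metrics at these two times are uniformly equivalent. The time $-1/N$ corresponds to $t_0$, and the curvature is given by \eqref{pol}.
\end{proof}

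\section{Existence of rational curves}

We fix $k,t_0,E,\beta$ as in Proposition \ref{bpf}. The flow now plays no further role. We write $\omega=\omega_{t_0}$ and $\rho=\rho_{t_0}$, and measure all distances and norms at time $t_0$. By interior estimates, $\beta$ and the holomorphic sections of unit $L^2$ norm have uniformly bounded derivatives of every order. As before,
$$\theta:=k\omega-\rho+\ddbar\log\beta\geq0.$$
For $x\in M$, let $\sigma_x$ be a section of unit norm with $|\sigma_x(x)|^2=\beta(x)$. Completing it to an orthonormal basis by sections $\sigma_a$, we define
$$q_x:=\frac{\beta}{|\sigma_x|^2}=1+\sum\nolimits_a\left|\frac{\sigma_a}{\sigma_x}\right|^2.$$
Then $q_x(x)=1$. Let $\Omega_x$ be the connected component of $\{q_x<2\}$ containing $x$.

\begin{lemma}\label{domain}
There exists $D$ such that the following hold for all $x\in M$.
\begin{enumerate}
\item $\Omega_x\subseteq B(x,D)$.
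\item $0\leq\ddbar q_x\leq4\theta$ and $\sqrt{-1}\partial q_x\wedge\bar\partial q_x\leq4\theta$ on $\Omega_x$.
\item $\rho-\ddbar\log|\sigma_x|^2=k\omega$ on $\Omega_x$. In particular, $K_M^{-1}$ is positive on $\Omega_x$, and every rational curve $u$ in $\Omega_x$ satisfies $\int u^*\omega_0=2\pi T\ell(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $1/q_x$ has uniformly bounded gradient and integral. Each point of $\Omega_x$ is the center of a ball of definite radius and volume on which $1/q_x>\frac14$. There can only be a bounded number of disjoint such balls, and $\Omega_x$ is connected.

(ii) The Cauchy-Schwarz inequality gives $\sqrt{-1}\partial q_x\wedge\bar\partial q_x\leq(q_x-1)\ddbar q_x$. Hence $\theta=\ddbar\log q_x\geq q_x^{-2}\ddbar q_x$.

(iii) The section $\sigma_x$ trivializes $E=L^k\otimes K_M^{kT}$ over $\Omega_x$.
\end{proof}

Given any sequence $x_i\in M$, pass to a subsequence so that $(M,\omega,J,x_i)$ converges smoothly to $(M_\infty,\omega_\infty,J_\infty,x_\infty)$ via embeddings $\psi_i$, and so that $\beta$ and $|\sigma_{x_i}|^2$ converge as well. Let $q$ be the limit of $q_{x_i}$, and let $\Omega$ be the component of $\{q<2\}$ containing $x_\infty$. As in Lemma \ref{domain}, $\Omega$ is bounded and $K_\Omega^{-1}$ is positive. Each compact subset of $\Omega$ is mapped into $\Omega_{x_i}$ for large $i$. Set
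$$\Omega':=\Omega\cap\{q<\tfrac32\}\Subset\Omega,\qquad Z:=\Omega\cap\{q=1\}.$$

\begin{lemma}\label{proper}
After passing to a subsequence, there are holomorphic maps $F_i:\Omega_{x_i}\to\IC^p$ such that $F_i\circ\psi_i$ converges locally smoothly to a holomorphic map $F:\Omega\to\IC^p$, with $F=0$ on $Z$ and $|F|>\frac12$ on $\partial\Omega'$.
\end{lemma}

\begin{proof}
For $y\in\partial\Omega'$, choose a section $\sigma$ of unit norm orthogonal to $\sigma_{x_i}$ that maximizes $|\sigma(\psi_i(y))|$. Then $w_{i,y}:=\sigma/\sigma_{x_i}$ satisfies $|w_{i,y}|^2\leq q_{x_i}-1\leq1$ on $\Omega_{x_i}$, and $|w_{i,y}(\psi_i(y))|^2\to\frac12$. These functions are uniformly Lipschitz near $\psi_i(\partial\Omega')$. Take them as the components of $F_i$, with $y$ ranging over a sufficiently fine finite net in $\partial\Omega'$. If $\partial\Omega'=\emptyset$, take $F_i=0$.
\end{proof}

Let $\IB\subseteq\IC^p$ be the ball of radius $\frac12$, and set
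$$U:=\Omega'\cap F^{-1}(\IB),\qquad U_i:=\psi_i(\Omega')\cap F_i^{-1}(\IB).$$
Then $Z\subseteq U$, and the maps $F:U\to\IB$ and $F_i:U_i\to\IB$ are proper for large $i$. Recall that a manifold with a proper finite holomorphic map to a ball is Stein.

\begin{prop}\label{fiber}
For some choice of the sequence $(x_i)$, the map $F:U\to\IB$ has a fiber of positive dimension.
\end{prop}

\begin{proof}
Call $x\in M$ \emph{$\Lambda$-good} if there is $\phi\in C_c^\infty(B(x,D))$ with $|\phi|+|\ddbar\phi|\leq\Lambda$ such that $\ddbar\phi+\Lambda\theta$ is non-negative on $M$ and at least $\Lambda^{-1}\omega$ on $B(x,\Lambda^{-1})$.

Suppose that every point is $\Lambda$-good for a fixed $\Lambda$. Let $\phi$ be the sum of the corresponding functions over a maximal $\Lambda^{-1}$-separated subset of $M$. The number of summands near each point is uniformly bounded, so $\phi$ and $\ddbar\phi$ are bounded, and $\ddbar\phi+\Lambda'\theta\geq\Lambda^{-1}\omega$ for some $\Lambda'$. That is,
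$$k\big(\omega-(T-t_0)\rho\big)+\ddbar\big(\log\beta+\phi/\Lambda'\big)\geq c\,\omega,$$
contrary to Lemma \ref{extend}(ii). We may therefore choose $x_i$ which is not $i$-good.

Suppose that the resulting map $F$ has finite fibers. Then $U$ is Stein and carries a smooth strictly plurisubharmonic function $\zeta$. Choose $\epsilon>0$ so that $V:=\Omega\cap\{q<1+3\epsilon\}\Subset U$, and a cutoff function $\chi$ equal to $1$ on $(-\infty,1+\epsilon]$ and to $0$ on $[1+2\epsilon,\infty)$. For large $i$, the function
$$\phi_i:=\chi(q_{x_i})^2\,\zeta\circ\psi_i^{-1}$$
has compact support in $\psi_i(V)$, and we extend it by zero. There $\zeta\circ\psi_i^{-1}$ is uniformly strictly plurisubharmonic and bounded in $C^2$. Lemma \ref{domain}(ii) and the Cauchy-Schwarz inequality thus give
$$\ddbar\phi_i\geq c\,\chi(q_{x_i})^2\omega-C\theta\qquad\text{on }\psi_i(V),$$
with $c,C>0$ independent of $i$. As $\chi(q_{x_i})=1$ on a ball of definite radius about $x_i$, these points are all $\Lambda$-good for a single $\Lambda$. This is a contradiction.
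\end{proof}

We next recall two results on rational curves. Let $\Hol(\IP^1,U)$ denote the complex space of holomorphic maps $\IP^1\to U$.

\begin{theorem}\label{mori}
Let $U$ be a complex manifold with $K_U^{-1}$ positive, and let $F:U\to\IB$ be a proper holomorphic map.
\begin{enumerate}
\item Every fiber of $F$ of positive dimension contains a rational curve.
\item If $u$ minimizes $\ell$ among the rational curves in $U$, then
$$\dim_u\Hol(\IP^1,U)\leq1+\dim(U\times_{\IB}U).$$
\end{enumerate}
\end{theorem}

\begin{proof}
Over smaller balls, $F$ is a projective morphism with $-K_U$ relatively ample. Part (i) is then Kawamata's theorem on extremal rational curves \cite{Kaw}, proved for projective morphisms of complex analytic spaces in \cite{Fuj}.

For (ii), reparametrize so that $u(0)\neq u(\infty)$. Each rational curve lies in a fiber of $F$, so $u'\mapsto(u'(0),u'(\infty))$ maps $\Hol(\IP^1,U)$ to $U\times_{\IB}U$. The fiber of this map through $u$ consists of curves in a projective fiber of $F$ passing through two fixed points. If it had dimension at least two at $u$, then bend-and-break \cite[Proposition 3.2]{Deb} would produce a rational curve of smaller degree.
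\end{proof}

We fix $(x_i)$ as in Proposition \ref{fiber}, and show that the curves in the limit come from $M$.

\begin{prop}\label{persist}
For infinitely many $i$, the set $U_i$ contains a rational curve.
\end{prop}

\begin{proof}
Suppose not. By Theorem \ref{mori}(i), $F_i$ has finite fibers for all large $i$. Hence $U_i\cap\{|F_i|<r\}$ is Stein for each $r\leq\frac12$.

On the other hand, $U$ contains a rational curve, and we choose one, $u$, of minimal degree $\ell(u)\geq1$. No small perturbation of $u$ is $\psi_i^*J$-holomorphic, so Lemma \ref{kuranishi} gives $\dim_u\Hol(\IP^1,U)\geq\ell(u)+n+1$. By Theorem \ref{mori}(ii),
$$\dim(U\times_{\IB}U)\geq n+1.$$
Take an irreducible component of $U\times_\IB U$ of maximal dimension. Its image $\Sigma\subseteq\IB$ is an irreducible analytic set of some dimension $d'\leq n$, and for each $y\in\Sigma$,
\begin{equation}\label{notsemismall}
2\dim F^{-1}(y)+d'\geq n+1.
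\end{equation}

Choose a linear map $\pi:\IC^p\to\IC^{d'}$ for which $\pi(\Sigma)$ has non-empty interior. By Sard's theorem, there is $y\in\Sigma$ such that $c:=\pi(y)$ is a regular value of $\pi\circ F$ on $U$. Fix $r\in(|y|,\frac12)$, and set
$$S:=U\cap\{\pi\circ F=c,\ |F|<r\},\qquad S_i:=U_i\cap\{\pi\circ F_i=c,\ |F_i|<r\}.$$
For large $i$, $S_i$ is a Stein manifold of dimension $n-d'$. By \eqref{notsemismall}, $S$ contains a compact irreducible analytic set $V$ of dimension $d$ with $2d>n-d'$. The theorem of Andreotti-Frankel \cite{AF} gives $H^{2d}(S_i;\mathbb{R})=0$, so $\omega^d$ is exact on $S_i$.

By the implicit function theorem, there are smooth maps $\iota_i$ from a neighborhood of $V$ in $S$ to $S_i$ such that $\psi_i^{-1}\circ\iota_i$ converges to the inclusion in $C^1$. Stokes' theorem now yields
$$0=\int_V\iota_i^*\omega^d\longrightarrow\int_V\omega_\infty^d>0,$$
a contradiction.
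\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{upper}, we may assume that $T<\infty$, and it suffices to find the curve $u$. Passing to the universal cover preserves bounded geometry and the time $T$, and rational curves in the cover project to $M$. So assume that $M$ is simply connected. Then $H_2(M;\mathbb{Z})=\pi_2(M)$, and after scaling, $[\omega_0]/2\pi$ is integral. Consequently $\omega_0$ is the curvature of a unitary connection on a line bundle $L$. This connection defines a holomorphic structure because $\omega_0$ has type $(1,1)$.

By Proposition \ref{persist}, some $U_i\subseteq\Omega_{x_i}$ contains a rational curve. Let $u$ be one of minimal degree. Lemma \ref{domain}(iii) gives $\ell(u)\geq1$ and $\int u^*\omega_0=2\pi T\ell(u)$. Finally, Lemma \ref{kuranishi} and Theorem \ref{mori}(ii) show that
$$\ell(u)+n\leq\dim_u\Hol(\IP^1,U_i)\leq2n+1.\qedhere$$
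\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In both cases of (i), $\omega_0$ is polarized and $M$ has no rational curves, so $T_{\rm rat}=\infty$. In (ii), the inequality $\Box R\geq R^2/n$ gives $T\leq n/c$, and the curve of Theorem \ref{main} has area at most $2\pi(n+1)T$.
\end{proof}

\appendix
\section{Almost flat line bundles}

The following lemma, a version of the holonomy argument in \cite{DS}, is used in Proposition \ref{peak}.

\begin{lemma}\label{holonomy}
Let $U$ be a compact Riemannian manifold with smooth boundary. Let $(E_i,\mathcal D_i)$ be Hermitian line bundles with unitary connections over $U\times[-1,-s_i]$, where $s_i\searrow0$, whose curvatures converge to zero locally smoothly. Given $\epsilon>0$, there exists $j\in\mathbb{N}$ such that along a subsequence, $E_i^j$ has a section $\xi_i$ of unit norm over $U\times\{-1/j\}$ with $|\mathcal D_i\xi_i|\leq\epsilon$.
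\end{lemma}

\begin{proof}
We first work on $U\times\{-1\}$. The real Chern classes of $E_i$ lie in a lattice and tend to zero, so $c_1(E_i)$ is torsion for large $i$. If $j'$ annihilates the torsion of $H^2(U;\mathbb{Z})$, then $E_i^{j'}$ is trivial. Its connection is $d+\sqrt{-1}a_i$ with $da_i\to0$. By Hodge theory, there are one-forms $b_i\to0$ with $db_i=da_i$.

The classes of $a_i-b_i$ converge along a subsequence in the compact torus $H^1(U;\mathbb{R})/2\pi H^1(U;\mathbb{Z})$. A suitable multiple $j''$ of the limit is as close to zero as we wish. We may therefore choose $j''$ so that for large $i$, the form $j''(a_i-b_i)$ is gauge equivalent to a closed form of norm less than $\epsilon/4$. With $j:=j'j''$, the bundle $E_i^j$ then has a unit section whose covariant derivative has norm less than $\epsilon/2$.

Now parallel transport this section along the intervals $\{y\}\times[-1,-1/j]$. Its covariant derivative along $U$ changes by an integral of the curvature, which tends to zero as $i\to\infty$.
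\end{proof}

\section{Persistence of Rational Curves}

The following lemma is used in Section 5.

\begin{lemma}\label{kuranishi}
Let $u$ be a rational curve in a complex $n$-manifold $(U,J)$. Then $\dim_u\Hol(\IP^1,U)\geq\ell(u)+n$. Suppose that equality holds, and that complex structures $J_i$ converge smoothly to $J$ near $u(\IP^1)$. Then each $C^1$-neighborhood of $u$ contains a $J_i$-holomorphic map for all large $i$.
\end{lemma}

\begin{proof}
Cover $u(\IP^1)$ by holomorphic charts $\phi_a$, and let $\chi_a$ be a subordinate partition of unity on $\IP^1$. For $z\in\IP^1$, the map
$$y\mapsto\sum\nolimits_a\chi_a(z)\,(d\phi_a|_{u(z)})^{-1}\big(\phi_a(y)-\phi_a(u(z))\big)\in T_{u(z)}U$$
is a holomorphic chart near $u(z)$ which depends smoothly on $z$. These charts identify maps near $u$ with small $C^{1,\alpha}$ sections $\xi$ of $u^*TU$. The Cauchy-Riemann equation becomes
$$\mathcal F(\xi):=\bar\partial\xi+Q(z,\xi)=0,$$
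where $Q=O(|\xi|^2)$ is holomorphic in $\xi$. Thus $\mathcal F$ is a holomorphic map of Banach spaces. Its derivative at $0$ has kernel $H^0:=H^0(u^*TU)$ and cokernel $H^1:=H^1(u^*TU)$. Lyapunov-Schmidt reduction identifies the germ of $\Hol(\IP^1,U)$ at $u$ with the zero set of a holomorphic germ $\kappa:(H^0,0)\to(H^1,0)$. As $\dim H^0-\dim H^1=\ell(u)+n$, the inequality follows.

If equality holds, then there is a subspace of $H^0$ of dimension $\dim H^1$ on which $\kappa$ has an isolated zero at the origin. This zero has positive degree because $\kappa$ is holomorphic. After projecting onto its $J$-antilinear part, the $J_i$-holomorphic curve equation is equivalent to $\mathcal F_i(\xi)=0$, where $\mathcal F_i\to\mathcal F$ in $C^1$. The same reduction yields continuous maps $\kappa_i$, converging uniformly to $\kappa$ near $0$, whose zeros correspond to $J_i$-holomorphic maps. By invariance of the degree, $\kappa_i$ has a zero in any given neighborhood of $0$ once $i$ is large.
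\end{proof}

\end{document}
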